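# One Ball Determines a Hard Ball Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a gas of $N$ elastic balls on a flat torus of dimension $d\ge 2$, in which a single ball is observed. We prove that, for almost every initial condition, the path of this ball and the total energy determine the positions and velocities of all the balls, up to a relabelling of identical ones. This holds for all masses and radii, and hence at every density. Neither the dynamics nor the observable is perturbed. When the number of collisions per unit time is uniformly bounded, a finite piece of the path suffices. As an application, the velocity process of one ball has the Kolmogorov–Sinai entropy of the whole gas. The proof combines Poincaré recurrence with the Galois theory of the collision equations.

## 1 Introduction

How much of a deterministic system can be recovered from a partial observation is a basic question in control theory, time series analysis and statistical mechanics. The classical example in the last of these fields is a tagged particle in a fluid. For hard spheres in the low density limit, its velocity converges to a Markov jump process (van Beijeren et al., 1980), and its rescaled position converges to a Brownian motion (Bodineau et al., 2016). In these limits the other particles appear only as noise. We ask whether any information about them has been lost before the limit is taken.

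We consider $N\ge2$ balls with masses $m_i>0$ and radii $r_i\in(0,1/2)$ on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, where $d\ge2$. They move freely and collide elastically. The phase space
$$M=\{(q,v)\in(\mathbb T^d)^N\times(\mathbb R^d)^N:\ \operatorname{dist}(q_i,q_j)>r_i+r_j\text{ for }i\ne j\}$$
is assumed to be non-empty, but it may be disconnected. The energy is $H=\frac12\sum m_i|v_i|^2$, and $\mu$ is the probability measure proportional to $e^{-H}dq\,dv$.

A point $x\in M$ is *regular* if its trajectory exists for all times, and its collisions are binary, non-grazing, occur one at a time and do not accumulate. Almost every point is regular, and the flow $S^t$ preserves $\mu$ (Alexander, 1975; Cornfeld et al., 1982). We observe the path $q_1(t)$ of the first ball, which we call the *record*.

A collision of ball 1 reveals the point of contact and the impulse. It does not reveal the identity or the tangential velocity of the partner. Collisions among the other balls are not seen at all, and at high density most balls may never meet ball 1. Nevertheless, our main result shows that the record and the energy almost surely determine the whole state.

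One motivation comes from Gaspard et al. (1998), who used the entropy of a Brownian particle's path as a lower bound for the Kolmogorov–Sinai entropy of the surrounding fluid. Dettmann et al. (1999) and Grassberger and Schreiber (1999) disputed what can be concluded at finite resolution. Behind this debate is a question of principle: does the bound become an equality as the resolution improves? We show that it does for hard balls. To our knowledge, neither this equality nor the reconstruction theorem was known for $N\ge3$.

General reconstruction theory does not answer the question. Takens (1981) and the almost sure version of Barański et al. (2020) require a generic observable, whereas ours is prescribed and our flow is discontinuous. Rank conditions (Hermann and Krener, 1977; see Calvello et al., 2026, for a recent use) give local uniqueness from time derivatives of the observation. Between collisions, these derivatives say nothing about the hidden balls. Single-site identification results for quantum lattices (Chen et al., 2025) concern generic Hamiltonians and allow the probe to be controlled.

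The closest work in method is that of Simányi and Szász (1999), who described a hard ball trajectory by a tower of quadratic field extensions. We also use the algebraic view of observability of Diop and Fliess (1991), and the convexity of the linearised flow (Sinai and Chernov, 1987). Our main new tool is a degree estimate that controls ramification in the tower. We do not use ergodicity, which Simányi (2013) established for balls of equal radius with connected configuration space.

Section 1.1 introduces the notation. Section 2 states the main results, and Section 3 applies them to entropy. Section 4 collects the tools, and Section 5 proves the main results. The arguments about degrees and valuations are in the Appendix.

### 1.1 Preliminaries

Lift all paths to $\mathbb R^d$. Between collisions a ball moves along $t\mapsto a+tv$, and we call $\ell=(a,v)$ its *line*. A *state* $z$ is an $N$-tuple of lines. For complex vectors, $u^2=u\cdot u$ is the bilinear square.

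A *collision type* is a triple $c=(i,j,\kappa)$ with $i<j$ and $\kappa\in\mathbb Z^d$. Put $y=a_i-a_j-\kappa$, $u=v_i-v_j$, $\rho=r_i+r_j$, and
$$\Delta_c(z)=\rho^2u^2-y^2u^2+(y\cdot u)^2. \tag{1.1}$$
Given a root $\delta$ of $\delta^2=\Delta_c(z)$, define
$$t=\frac{\delta-y\cdot u}{u^2},\qquad \nu=y+tu,\qquad u'=u-\frac{2\delta}{\rho^2}\nu,\qquad y'=\nu-tu'. \tag{1.2}$$
Then $\nu^2=\rho^2$ and $u\cdot\nu=\delta=-u'\cdot\nu$. The outgoing state $z'$ has relative line $(y',u')$. The centre of mass line of the pair and all other lines are unchanged. The physical collision corresponds to $\delta<0$. Since $y'-y=t(u-u')$, the root $\delta$ is a rational function of the incoming and outgoing lines of the pair.

Let $X_c=\{(z,\delta):u^2\ne0,\ \delta^2=\Delta_c(z)\}$. The maps $\Theta(z,\delta)=(z',\delta)$ and $\varepsilon(z,\delta)=(z,-\delta)$ are automorphisms of $X_c$, and $\varepsilon\Theta\varepsilon=\Theta^{-1}$. We write $\Theta^k(z,\delta)=(z^{(k)},\delta)$. Set
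$$\tau=-\frac{y\cdot u}{u^2},\qquad p=y+\tau u,\qquad J^2=p^2u^2=\rho^2u^2-\delta^2,\qquad e_\pm=u\pm\frac{\mathrm i\,u^2}{J}\,p .$$
By (1.2), $\Theta$ preserves $u^2$ and $J^2$. Keeping the root $J\ne0$ fixed, it acts by
$$e_\pm\mapsto f^{\pm1}e_\pm,\qquad \tau\mapsto\tau+\frac{2\delta}{u^2},\qquad\text{where}\quad f=\frac{J+\mathrm i\delta}{J-\mathrm i\delta},\quad f+f^{-1}=2-\frac{4\delta^2}{\rho^2u^2}. \tag{1.3}$$

**Lemma 1.1.** *Let $B$ be a field of characteristic zero, $a',v'\in B^d$ and $\rho\in B\setminus\{0\}$. With $y=a-a'$ and $u=v-v'$, the polynomial (1.1) is irreducible in $B[a,v]$. It determines $a'$, $v'$ and $\rho^2$, even if it is known only up to a constant factor.*

*Proof.* Over $B(u)$ it is a non-zero constant minus a quadratic form of rank $d-1$ in $y$. This is irreducible for $d\ge3$. For $d=2$ it equals $\rho^2u^2-\det(y,u)^2$, which is irreducible because $u^2$ is not a square. The coefficients of the quadratic form have no common factor in $B[u]$, so Gauss's lemma applies. The terms of total degree four fix the constant factor. The terms of degree two, one and zero in $a$ then give $v'$, $a'$ and $\rho^2$ in turn. ∎

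Let $F$ be the algebraic closure in $\mathbb C$ of the field generated by the masses and radii. It is countable. A point or state is *generic* if its $2dN$ coordinates are algebraically independent over $F$. Almost every point is generic.

For a regular point $x$, let $z_n$ be its successive states, and let $z_{n(t)}$ be the state at time $t$. Consecutive states are algebraic over each other, so the fields $K_n=F(z_n)$ have a common algebraic closure $\Omega\subset\mathbb C$. We write $K_{m,n}$, $K_{\le n}$, $K_{\ge n}$ and $K$ for the fields generated by the states in the corresponding ranges of indices. The fields $\mathcal R_{\le n}$, $\mathcal R_{\ge n}$ and $\mathcal R$ are defined in the same way, using only the lines of ball 1.

These fields do not depend on the lift. Replacing $x$ by $S^Tx$ with $T\in\mathbb Z$ only shifts their indices. Their degrees and transcendence degrees are Borel functions of $x$, since they are defined by countably many polynomial relations. We shall often use the following form of recurrence:
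$$\text{if }\varphi:M\to[0,\infty]\text{ is measurable and }\varphi\circ S^1\le\varphi,\text{ then }\varphi\circ S^1=\varphi\text{ a.e.} \tag{1.4}$$

A *derivation* always means an $F$-linear derivation $\Omega\to\mathbb C$. For generic $x$, a derivation is freely and uniquely specified by its values on one state, so it is a complex tangent vector at $x$. A derivation that vanishes on a subfield also vanishes on its algebraic closure.

## 2 Main results

Let $\Sigma$ be the group of permutations of the balls that fix ball 1 and preserve masses and radii. Points in the same $\Sigma$-orbit have the same record and energy. Our results say that this is almost surely the only ambiguity.

### 2.1 Observation on a half-line

**Theorem 2.1 (Reconstruction from one ball).** *For all $N,d\ge2$ and all masses and radii, the following holds for almost every $x\in M$. If $\tilde x$ is regular, $H(\tilde x)=H(x)$, and $\tilde q_1(t)=q_1(t)$ for every $t\ge0$, then $\tilde x\in\Sigma x$.*

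**Remark 2.1.** Only $x$ is required to be typical. An exceptional set cannot be avoided, since there are trajectories on which ball 1 never collides. By time reversal, the theorem also holds for the record on $t\le0$. In particular, at a given energy, the past of the tagged particle determines its future.

### 2.2 Observation on a finite window

**Assumption 2.1.** For every $E$ and $T$, the number of collisions during $[0,T]$ is bounded uniformly over regular trajectories of energy $E$.

Burago et al. (1998) proved such a bound for semi-dispersing billiards whose walls meet non-degenerately. We use it only in the second part of the next theorem.

**Theorem 2.2 (Reconstruction in finite time).** *For almost every $x$ there is a finite $T(x)$ such that at most countably many regular points have the same record as $x$ on $[0,T(x)]$. Under Assumption 2.1, $T(x)$ can be chosen so that all such points of energy $H(x)$ lie in $\Sigma x$.*

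## 3 Application to the entropy of a tagged particle

Fix $E>0$. Let $M_E$ be the set of points with energy $E$ and total momentum zero, modulo common translations, with its normalised Liouville measure. Let $h_{\rm KS}$ be the Kolmogorov–Sinai entropy of the flow on $M_E$.

Sample $v_1(t)$ at the times $t\in2^{-n}\mathbb Z$, and retain only the dyadic cube of side $2^{-n}$ containing each sample. Let $h_n$ be the entropy per unit time of this finite-valued stationary sequence.

**Corollary 3.1 (Entropy of one ball).** *The velocity process of ball 1 generates the $\sigma$-algebra of $\Sigma$-invariant subsets of $M_E$, modulo null sets. Moreover, $h_n\uparrow h_{\rm KS}$.*

*Proof.* Restrict the conclusion of Theorem 2.1 to points $\tilde x$ with the same total momentum as $x$. The resulting property is invariant under translations, Galilean boosts and scaling of velocities. By Fubini's theorem, it holds almost everywhere on $M_E$.

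Two points with the same velocity process have the same record after a translation. Hence this process separates $\Sigma$-orbits on a set of full measure, which gives the first claim.

A finite-to-one factor has the same entropy as the original system (Abramov and Rokhlin, 1962). The sampled sequences generate increasing factors of $S^1$. Together they generate the velocity process, because its paths are piecewise constant. The second claim follows. ∎

## 4 Preliminary results

A *chain* is a sequence of states $z_0,\dots,z_n$ with three properties:

- $z_0$ is generic;
- $z_j$ is obtained from $z_{j-1}$ by (1.2), with type $c_j$ and root $\delta_j$;
- between two occurrences of the same type there is a different type sharing a ball with it.

Every segment of a generic regular trajectory is a chain, because after a collision $|y'+tu'|$ increases until one of the two balls collides again. The reversal of a chain is a chain.

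Collisions on disjoint pairs commute. Exchanging two such adjacent collisions gives another chain with the same lines, roots and end states. We call a finite sequence of these exchanges a *reordering*.

The next three propositions are proved in the Appendix.

**Proposition 4.1 (Full degree).** *For every chain, $[K_{0,n}:K_0]=[K_{0,n}:K_n]=2^n$. Consequently, $K_{0,j}$ and $K_{j,n}$ are linearly disjoint over $K_j$.*

**Proposition 4.2 (The end states generate).** *For every chain, $K_{0,n}=K_0K_n$.*

**Proposition 4.3 (Recognising the next collision).** *Let $\ell=(a,v)$ be the line of ball $i$ in the first state of a chain, and let $B$ be the algebraic closure of the field generated over $F$ by the other lines of that state. Suppose that $g\in B[a,v]$ is irreducible, has positive degree in $a$, and is a square in $BK_{0,n}$. Then ball $i$ collides in the chain, and $g$ is a constant multiple of the discriminant (1.1) of its first collision, viewed in $B[a,v]$.*

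Call a subfield $\mathcal A\subset\Omega$ containing $F$ *bilateral* if, for every $n$, it is the algebraic closure of a subfield of $K_{\le n}$ and also of a subfield of $K_{\ge n}$. Reordering does not affect this property.

**Lemma 4.1.** *Let $x$ be generic and regular, and let $\mathcal A$ be bilateral. Consider a collision with incoming state $z^{(0)}$ and outgoing state $z^{(1)}$. If $h$ is a rational function over $F$ and $h(z^{(k)})\in\mathcal A$, then $h(z^{(k+2l)})\in\mathcal A$ for every $l\in\mathbb Z$.*

*Proof.* Write $z^{(0)}=z_{n-1}$. By Proposition 4.1, $\delta_n$ belongs to neither $K_{\le n-1}$ nor $K_{\ge n}$. So for each of these fields there is an automorphism of $\Omega$ that fixes it pointwise and changes the sign of $\delta_n$. Both automorphisms preserve $\mathcal A$. They send $z^{(k)}$ to $z^{(-k)}$ and $z^{(2-k)}$, respectively. Composing them proves the claim. ∎

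**Lemma 4.2.** *For almost every $x$, the algebraic closure of $\mathcal R$ is bilateral. So is the algebraic closure $\mathcal V$ of the field generated over $F$ by all velocities at all times.*

*Proof.* The transcendence degree of $\mathcal R_{\ge n(T)}$ is finite and non-increasing in $T\in\mathbb Z$. By (1.4) it is constant, and therefore equals that of $\mathcal R$. The same argument applies to the past and to the velocities. ∎

**Lemma 4.3.** *For almost every $x$ and every $t$, the graph of pairs that collide after time $t$ is connected.*

*Proof.* By invariance of $\mu$, it suffices to take $t=0$. Split the balls into two non-empty groups and let each evolve on its own. Choose balls $i,j$ in different groups, and put $b_l=q_i(l)-q_j(l)$. Adding $w$ to all velocities in the group of $i$ replaces $b_l$ by $b_l+lw$.

For $\kappa\ne0$, the functions $w\mapsto e^{2\pi\mathrm i\kappa\cdot(b_l+lw)}$, $l\ge1$, are orthonormal on $\mathbb T^d$. Hence $n^{-1}\sum_{l\le n}\phi(b_l+lw)\to\int\phi$ in $L^2(dw)$ for every smooth $\phi$. Taking $\phi$ to be a bump function near $0$ shows that the two balls overlap at some time for almost every $w$. By Fubini's theorem, the groups almost surely cannot evolve without colliding. ∎

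The following lemma is the almost sure sufficiency theorem of Simányi (2002). We give a short proof from Lemma 4.1, because we need it for arbitrary radii and without connectedness of $M$.

**Lemma 4.4.** *For almost every $x$, if a derivation $\xi$ annihilates all velocities, then there are $\alpha\in\mathbb C$ and $b\in\mathbb C^d$ such that $\xi a=\alpha v+b$ for every line $(a,v)$.*

*Proof.* The derivation vanishes on $\mathcal V$. At each collision, $(u-u')^2=4\delta^2/\rho^2$. Thus $\delta$, $\nu$ and $p=\nu-\delta u/u^2$ lie in $\mathcal V$, and $\xi y=-(\xi t)u$. We claim that $\xi t$ is the same for all collisions.

Order the collisions by the transitive closure of the relation "is earlier than and shares a ball with". By Lemma 4.3, it suffices to compare $c<c'$ with nothing between them in this order. After reordering they are consecutive. Let $z^{(k)}$ be the iterates associated with $c$, so that $z^{(1)}$ is the state between them.

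The time translation $a\mapsto v$, $v\mapsto0$ takes the value $-1$ on every collision time. Subtracting a multiple of it, we may assume $\xi t_c=0$. Then $\xi$ annihilates $y_c$, $u_c$ and $\delta_c$, so $\xi z^{(k)}$ is independent of $k$. Hence $\eta=\xi y_{c'}(z^{(k)})$ is independent of $k$.

By Lemmas 4.1 and 4.2, $u_{c'}(z^{(k)})$ and $p_{c'}(z^{(k)})$ lie in $\mathcal V$ for odd $k$. Therefore $\eta$ is parallel to $u_{c'}(z^{(k)})$ for every odd $k$. Since $c'$ shares a ball with $c$, (1.3) shows that the differences of these vectors span the plane of $e_+$ and $e_-$. Thus $\eta=0$ and $\xi t_{c'}=0$, proving the claim.

After the subtraction, we have $\xi t=0$ and $\xi y=0$ at every collision. So each $\xi a_i$ is constant in time, and colliding balls have the same value. Lemma 4.3 finishes the proof. ∎

**Lemma 4.5.** *Let $x$ be generic and regular. The differential form $\theta=\sum m_iv_i\cdot da_i$ on $\Omega$ is the same for all states. For every derivation $\xi$, the function*
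$$\Phi(t)=\sum m_i|\xi a_i+t\,\xi v_i|^2,$$
*computed in the state at time $t$, is convex on $\mathbb R$.*

*Proof.* At a collision only the relative motion changes. From $y=\nu-tu$, $y'=\nu-tu'$ and $u'^2=u^2$, we get $u'\cdot dy'-u\cdot dy=(u'-u)\cdot d\nu=0$. This proves the first claim.

Between collisions, $\Phi''=2\sum m_i|\xi v_i|^2$. At a collision the relative displacement changes from $\xi\nu-u\,\xi t$ to $\xi\nu-u'\xi t$. Since $\nu\cdot\xi\nu=0$, its length is unchanged. The real part of its Hermitian product with the relative velocity variation increases by $-2\delta|\xi\nu|^2/\rho^2\ge0$. Thus $\Phi$ is continuous and $\Phi'$ has non-negative jumps. ∎

## 5 Proof of the main results

We first show that the state is algebraic over the record. We then show that two trajectories with the same record and energy define the same Poisson bracket. Finally, we use this bracket to match their collisions one at a time.

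### 5.1 Algebraic reconstruction

**Proposition 5.1.** *For almost every $x$ and every $n$, the field $\Omega$ is algebraic over $\mathcal R_{\ge n}$, and*
$$K_{\ge n}=K_n\mathcal R_{\ge n}. \tag{5.1}$$

*Proof.* Let $\mathcal A$ be the algebraic closure of $\mathcal R$. Suppose that one incoming line of a collision has its coordinates in $\mathcal A$. By Lemmas 4.1 and 4.2, so do the lines $\ell_l$ of the same ball in all the states $z^{(2l)}$. We can write
$$\ell_l=C+\alpha\,(y^{(2l)},u^{(2l)}),$$
where $C$ is the centre of mass line of the two colliding lifts, up to a lattice translation, and $\alpha\ne0$ depends only on the masses.

By (1.3), the successive differences $D_l$ of the velocities of $\ell_l$ are non-zero and satisfy $D_{l+1}+D_{l-1}=(f^2+f^{-2})D_l$. Hence $f\in\mathcal A$. Also, $\ell_l-C$ is a linear combination of the sequences $f^{\pm2l}$ and $lf^{\pm2l}$. If $\mathsf E$ denotes the shift in $l$, then
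$$(\mathsf E-f^2)^2(\mathsf E-f^{-2})^2\ell_l=(1-f^2)^2(1-f^{-2})^2\,C.$$
Genericity makes $f$ transcendental over $F$, so $C$ has its coordinates in $\mathcal A$. The other incoming line and both outgoing lines therefore do too.

Starting from ball 1 and using Lemma 4.3, we eventually reach a state all of whose lines lie in $\mathcal A$. Thus $\mathcal A=\Omega$. The proof of Lemma 4.2 shows that $\mathcal R_{\ge n}$ has the same algebraic closure.

Next, $[\mathcal RK_{n(0)}:\mathcal R]$ is finite. By Poincaré recurrence, $[\mathcal RK_{n(T)}:\mathcal R]$ is bounded along a sequence of integers $T\to\infty$. For integers $s<T$, Proposition 4.2 gives $K_{\le n(T)}=K_{\le n(s)}K_{n(T)}$. Hence
$$D(s)=[K:\mathcal RK_{\le n(s)}]<\infty .$$
This quantity is non-increasing in $s$. It eventually equals $1$, because a finite extension is finitely generated. By (1.4) it always equals $1$. So $K=K_{\le n}\mathcal R_{\ge n}$ for every $n$. Since $K_{\le n}$ and $K_{\ge n}$ are linearly disjoint over $K_n$, this implies (5.1). ∎

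**Lemma 5.1.** *Let $Z\subset M$ be a null set. For almost every $x$ there is a finite $T_0$ with the following property. Every $\tilde x$ whose trajectory is regular on $[0,T_0]$ and has the same record there is generic, has the same field $\Omega$, and lies outside $Z$. In particular, there are at most countably many such points.*

*Proof.* By Proposition 5.1, we can choose $T_0$ so that $x$ is algebraic over the lines of ball 1 seen in $[0,T_0]$. These lines are algebraic over $F(\tilde x)$. Comparing transcendence degrees shows that $\tilde x$ is generic and that $F(\tilde x)$ has algebraic closure $\Omega$, which is countable.

Each coordinate of $x$ is a simple root of its minimal polynomial over $\mathbb Q(m_1,\dots,m_N,r_1,\dots,r_N)(\tilde x)$. By the implicit function theorem, $x=\psi(\tilde x)$, where $\psi$ belongs to a fixed countable family of real analytic maps from open subsets of $\mathbb R^{2dN}$ to $\mathbb R^{2dN}$. The union of the images of $Z$ under these maps is null. ∎

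### 5.2 Comparison of two trajectories with the same record

**Lemma 5.2.** *There is a set of full measure on which equality of two records for $t\ge0$ implies their equality for all $t\in\mathbb R$.*

*Proof.* For $T\in\mathbb Z$, let $A_T(x)$ be the set of regular points with the same record as $x$ on $[T,\infty)$. Let $\mu_x^T$ be the conditional law of $\mu$ given this record. By Lemma 5.1, $A_T(x)$ is almost surely countable. Hence $w_T(x)=\mu_x^T(\{x\})>0$ almost surely.

We have $w_T=w_0\circ S^T$ and
$$w_T(x)=w_{T-1}(x)\,\mu_x^T(A_{T-1}(x)).$$
By (1.4), $w_T$ is independent of $T$. It follows that, for almost every $x$, the measure $\mu_x^0$ is concentrated on $\bigcap_TA_T(x)$. Two such points with the same forward record have the same conditional measure, and therefore the same full record. ∎

**Lemma 5.3.** *There is a set of full measure on which any two points $x,\tilde x$ with the same energy and the same full record satisfy $\tilde\theta=\theta$ on their common field $\Omega$.*

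*Proof.* For a derivation $\xi$ and an integer $T$, put $|\xi|_T=|\xi q(T)|+|\xi v(T)|$, where $q(T)=a+Tv$. Let $\|\xi\|_{T,L}$ be the maximum of $|\xi(a+Tv)|+|\xi v|$ over the lines of ball 1 seen in $[T,T+L]$. This second quantity depends only on $\xi$ and the record. By Proposition 5.1, $\|\cdot\|_{0,L}$ is almost surely a norm for large $L$. We can therefore choose $L_j$ and $C_j$ so that
$$G_j=\{x:\ C_j^{-1}|\xi|_0\le\|\xi\|_{0,L_j}\le C_j|\xi|_0\text{ for all }\xi\}$$
has measure at least $1-2^{-j}$.

By Birkhoff's theorem, the forward and backward frequencies of integer visits to $G_j$ exist almost everywhere. Their deficits from $1$ have summable integrals, so they tend to $1$ as $j\to\infty$ almost everywhere. Take $x$ and $\tilde x$ with this property, and take $j$ such that all four frequencies exceed $1/2$. Then both trajectories lie in $G_j$ along a set $\mathcal T$ of integers that is unbounded in both directions.

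Put $\beta=\tilde\theta-\theta$. Since $\sum m_iv_i\cdot dq_i(T)=\theta+T\,dH$ and $\tilde H=H$, we have
$$\beta=\sum m_i\tilde v_i(T)\cdot d\tilde q_i(T)-\sum m_iv_i(T)\cdot dq_i(T).$$
The velocities are bounded, so $|\beta(\xi)|\le C|\xi|_T$ for $T\in\mathcal T$, with $C$ independent of $T$.

The form $\omega=d\theta$ equals $\sum m_i\,dv_i(T)\wedge dq_i(T)$ for every $T$. Define $\zeta$ by $\omega(\zeta,\cdot)=\beta$. Then $|\zeta|_T$ is bounded on $\mathcal T$. The convex function $\Phi$ of Lemma 4.5 is consequently constant, so $\zeta$ annihilates all velocities. By Lemma 4.4,
$$\beta=-\alpha\,dH-b\cdot dI,\qquad I=\sum m_iv_i,$$
for some $\alpha$ and $b$.

Consider the scaling derivation ($a\mapsto0$, $v\mapsto v$) and the boosts ($a\mapsto0$, $v\mapsto e$). Whether defined from $x$ or from $\tilde x$, they act in the same way on $\mathcal R$, and hence on $\Omega$. Both $\theta$ and $\tilde\theta$ vanish on them. With $\bar m=\sum m_i$, this gives
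$$2\alpha H+b\cdot I=0,\qquad \alpha I+\bar mb=0.$$
The velocities are not all equal, so $2\bar mH>|I|^2$. Therefore $\alpha=0$ and $b=0$. ∎

### 5.3 Matching the collisions

*Proof of Theorem 2.1.* Let $Z$ be a null set outside which all the preceding almost sure statements hold. Choose $x\notin Z$ satisfying Lemma 5.1 for this $Z$. Then $\tilde x\notin Z$ as well. By Lemmas 5.2 and 5.3, the two trajectories define the same symplectic form $d\theta$, and hence the same Poisson bracket on $\Omega$.

Say that a ball of $x$ is *matched* at time $t$ if some ball of $\tilde x$ has the same mass, radius, position and velocity at that time. Ball 1 is always matched. Suppose that a ball is matched at a time $t$ at which neither trajectory has a collision. Let $\ell=(a,v)$ be the common line, with the lifts chosen to agree.

Let $B$ be the set of elements of $\Omega$ that Poisson commute with the coordinates of $\ell$. In any state containing $\ell$, the Hamiltonian vector fields of these coordinates are non-zero multiples of the partial derivatives in $v$ and $a$. So $B$ is the algebraic closure of the field generated by the other lines of that state. This description holds for both trajectories.

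Let $\delta$ be the root at the next collision of our ball in $x$. Its partner's line $\ell'$ has coordinates in $B$, so $g=\delta^2$ is an irreducible element of $B[a,v]$ by Lemma 1.1. By (5.1) and the equality of the records,
$$\delta\in K_{n(t)}\mathcal R_{\ge n(t)}\subset B\,\tilde K_{\ge\tilde n(t)}.$$
Proposition 4.3, applied to $\tilde x$, shows that $g$ is proportional to the discriminant of the next collision of the matching ball.

By Lemma 1.1, the two partners have the same line $\ell'$, after lattice translation, and the same radius. They also have the same mass, since the bracket of a position coordinate of $\ell'$ with the corresponding velocity coordinate determines it. By (1.2), the collisions occur at the same time and have the same outgoing lines.

Thus a matched ball remains matched, and each ball that it hits becomes matched. By Lemma 4.3, all balls are matched at some time $t$. Distinct balls have distinct positions, so $S^t\tilde x\in\Sigma S^tx$. Running the flow backwards gives $\tilde x\in\Sigma x$. ∎

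*Proof of Theorem 2.2.* The first claim is contained in Lemma 5.1. Under Assumption 2.1, only finitely many sequences of collision types occur on $[0,T_0]$ at energy $H(x)$, if the initial lifts lie in the unit cube.

For each sequence, the initial points producing it and the given record form a semialgebraic set. This set is countable by Lemma 5.1, and hence finite. So there are only finitely many regular candidates of energy $H(x)$. By Theorem 2.1, each candidate outside $\Sigma x$ has a record that differs from that of $x$ at some finite time. Take $T(x)$ larger than $T_0$ and all these times. ∎

## 6 Conclusion

We have shown that observing one ball of a finite hard ball gas of known energy almost surely loses nothing except the labels of identical balls. In particular, the tagged velocity carries the full Kolmogorov–Sinai entropy, at every density.

Our results concern exact observations. They give no bound on the window $T(x)$, or on the resolution at which $h_n$ approaches $h_{\rm KS}$. They are therefore compatible with the Markovian behaviour seen in kinetic limits, and with the objections to inferring microscopic chaos from coarse data. The dependence of these two scales on $N$ remains open.

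## A Appendix

### A.1 Degree of a hypersurface across one collision

Throughout the Appendix, $\deg$ means total degree in the position variables $a_1,\dots,a_N$ only. Thus $\deg\Delta_c=2$. A *prime* is an irreducible polynomial in $F[z]$ of positive degree, taken up to a scalar.

Fix a type $c$. For $k\ge1$, put $\mathsf N_kP=P(z^{(k)})P(z^{(-k)})$. This is even in $\delta$, so it belongs to $F[z,1/u^2]$.

**Lemma A.1.** *For every non-zero $P\in F[z]$, we have $\deg\mathsf N_kP\ge2\deg P$.*

*Proof.* After translating $a_j$, we may assume $\kappa=0$. Let $W$ be the irreducible variety of pairs $w=(z,J)$ with $J^2=y^2u^2-(y\cdot u)^2$ and $Ju^2\ne0$. For $d=2$ we take the component $J=\det(y,u)$.

Let $g_{\lambda,h}$ act on $W$ by $e_\pm\mapsto\lambda^{\pm1}e_\pm$ and $\tau\mapsto\tau+h$, fixing $J$, the centre of mass line of the pair, and the other lines. Let $D_\Lambda$ multiply $J$ and all positions by $\Lambda$. Then $g_{\lambda,\Lambda h}D_\Lambda=D_\Lambda g_{\lambda,h}$.

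On $W$, write $P=\sum P_{m,n}$, where $P_{m,n}$ has weight $m$ under $g_{\lambda,0}$ and weight $n$ under $D_\Lambda$. For each $m$ that occurs, let $n_m$ be the largest corresponding $n$. Then $\deg P=\max_mn_m$.

At $D_\Lambda w$, choose the root $\delta=\mathrm i\Lambda J(1+O(\Lambda^{-2}))$ as $\Lambda\to\infty$. It gives $f=\rho^2u^2(2\Lambda J)^{-2}(1+O(\Lambda^{-2}))$. Both are Laurent series in $\Lambda^{-1}$ whose coefficients depend only on $J$ and $u^2$. By (1.3), for either sign of $k$,
$$P(z^{(k)})=\sum_m f^{km}\sum_n\Lambda^nP_{m,n}\big(g_{1,\,2k\delta/(\Lambda u^2)}w\big).$$
The $m$-th summand has leading exponent exactly $n_m-2km$, because $w\mapsto g_{1,2\mathrm ikJ/u^2}w$ is an automorphism of $W$. Its coefficients have weight $m$, so different summands cannot cancel. Therefore
$$\deg\mathsf N_kP=\max_m(n_m-2km)+\max_m(n_m+2km)\ge2\deg P.\qquad∎$$

The projection $\pi:X_c\to\{u^2\ne0\}$ is a double cover, unramified where $\delta\ne0$. Let $P$ be irreducible and not a factor of $u^2\Delta_c$. A *sheet* of $P$ is an irreducible component of $\pi^{-1}\{P=0\}$. There is either one sheet, or there are two exchanged by $\varepsilon$.

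For a sheet $Y$, let $[Y]$ be the irreducible polynomial vanishing on $\pi(Y)$. Put $e(Y)=2$ if $\varepsilon Y=Y$, and $e(Y)=1$ otherwise. The divisor of a norm is the push-forward of the divisor. So, up to a factor of degree zero,
$$\mathsf N_kP=\prod_{Y\text{ a sheet of }P}[\Theta^kY]^{\,e(\Theta^kY)}. \tag{A.1}$$
We call the polynomials $[\Theta Y]$ the *$c$-neighbours* of $P$. This relation is symmetric, since $\Theta\varepsilon\Theta=\varepsilon$. No $c$-neighbour equals $\Delta_c$.

**Lemma A.2.** *Let $P\ne\Delta_c$ be a prime, and let $k\ge1$.*

*(a) If $P$ has a single sheet $Y$, then $\deg[\Theta^kY]\ge\deg P$.*

*(b) Some $c$-neighbour of $P$ has degree at least $\deg P$.*

*(c) If $c'\ne c$ shares a ball with $c$, then $\Delta_{c'}$ has a single sheet $Y$, and $\deg[\Theta^kY]\ge4$.*

*Proof.* Part (a) follows from (A.1) and Lemma A.1.

For the other parts, we first consider a sheet with $\Theta^nY=Y$ for some $n\ge1$. We claim that one of the following holds:

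1. $\delta^2/u^2$ is constant on $Y$;
2. $[\Theta Y]=[Y]$, and $\{[Y]=0\}$ is invariant under $(y,u)\mapsto(-y,-u)$.

If the first fails, then at a generic point of $Y$ we have $J\delta\ne0$, and $f$ is not a root of unity. The function $[Y](g_{\lambda,h}w)$ is a polynom in $\lambda^{\pm1}$ and $h$. It vanishes at $(f^{nl},2nl\delta/u^2)$ for all integers $l$. The sequences $l^jf^{nml}$ are linearly independent, so it vanishes identically. Taking $(\lambda,h)=(f,2\delta/u^2)$ and $(-1,0)$ gives the second alternative.

(b) By (a), we may assume that there are two sheets $Y_1$ and $Y_2=\varepsilon Y_1$. Put $P_l=[\Theta Y_l]$ and $e_l=e(\Theta Y_l)$. Then
$$e_1\deg P_1+e_2\deg P_2\ge2\deg P .$$
This suffices if $e_1=e_2=1$. If, say, $e_1=2$, then $\Theta^2Y_1=Y_2$. Applying (A.1) and Lemma A.1 to $P_1$ gives $2\deg P_1\le\deg P$. If $e_2=1$, it follows that $\deg P_2\ge\deg P$.

Finally, suppose $e_1=e_2=2$. Then $\Theta^4Y_1=Y_1$. In the second alternative above, $P_1=P$. In the first, both $P$ and $P_1$ divide $\Delta_c-\gamma u^2$ for a constant $\gamma$. This polynomial has degree two and no non-constant factor of degree zero, so all its irreducible factors have equal degree. Both cases contradict $2\deg P_1\le\deg P$.

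(c) The polynomial $\Delta_c$ takes both signs on the smooth real points of $\{\Delta_{c'}=0\}$. If the types share exactly one ball, this is because the line of the other ball of $c$ is unconstrained. If they have the same pair, it is because the tangent lines to a sphere include both lines that cut and lines that miss a different sphere of the same radius.

If $\Delta_c$ were a square in the function field of this hypersurface, complex conjugation would show that $\Delta_c$ or $-\Delta_c$ is the square of a real rational function. The change of sign excludes this, so there is a single sheet $Y$.

The change of sign also excludes the first alternative above. The second is excluded by Lemma 1.1, since $(y,u)\mapsto(-y,-u)$ changes the line about which $\Delta_{c'}$ is centred. Hence $\Theta^{2k}Y\ne Y$, which means that $e(\Theta^kY)=1$. Now (A.1) and Lemma A.1 give the bound. ∎

### A.2 Proof of preliminary results

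Call a collision in a chain *exposed* if it shares no ball with any earlier collision of the chain. An extension of a valuation with value group $\mathbb Z$ is *unramified* if its value group is still $\mathbb Z$. All our valuations are trivial on $F$.

We use two standard facts. Adjoining the square root of a unit gives an unramified extension. Also, two unramified extensions of a valuation to linearly disjoint algebraic extensions have a common unramified extension to the compositum.

**Lemma A.3.** *Let $P$ be a prime different from $\Delta_{c_j}$ for every exposed collision $c_j$ of a chain. Then the valuation $\operatorname{ord}_P$ of $K_0$ has an unramified extension to $K_{0,n}$, whose restriction to $K_n$ is $\operatorname{ord}_{P'}$ for a prime $P'$.*

*Proof of Proposition 4.1 and Lemma A.3.* We prove both by induction on $n$. They are trivial for $n=0$.

Apply the lemma to the reversed chain $z_{n-1},\dots,z_0$ and $P=\Delta_{c_n}$. Its hypothesis holds by the third property in the definition of a chain. We obtain a $\mathbb Z$-valued valuation of $K_{0,n-1}$ for which $\Delta_{c_n}(z_{n-1})$ has value $1$. Hence $\delta_n\notin K_{0,n-1}$. Together with time reversal, this proves the proposition for length $n$.

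For the lemma, put $P_0=P$. Using Lemma A.2(b), choose each $P_j$ to be a $c_j$-neighbour of $P_{j-1}$ with $\deg P_j\ge\deg P_{j-1}$. This construction can stop only if $P_{j-1}=\Delta_{c_j}$.

Suppose that it stops there. All the preceding degrees are then at most two. Go backwards through the chain. Across a collision disjoint from $c_j$, the only neighbour of $\Delta_{c_j}$ is itself. Across a collision sharing a ball with $c_j$, its only neighbour has degree at least four, by Lemma A.2(c). So $c_j$ is exposed and $P=\Delta_{c_j}$, contrary to the hypothesis.

We now extend the valuation one step at a time. At step $j$, the element $\Delta_{c_j}(z_{j-1})$ is a unit, so every extension is unramified. On $K_{j-1}(\delta_j)$ it is the valuation of a sheet of $P_{j-1}$. By the proposition, $\delta_j\mapsto-\delta_j$ is an automorphism over $K_{0,j-1}$. Composing with it if necessary, we obtain the sheet used to define $P_j$. The restriction to $K_j$ is then $\operatorname{ord}_{P_j}$. ∎

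*Proof of Proposition 4.2.* We use induction on $n$. If all collisions are exposed, their incoming and outgoing lines occur in $z_0$ and $z_n$, so all roots lie in $K_0K_n$. Otherwise, reorder the chain so that the exposed collisions are $c_1,\dots,c_r$, and so that $c=c_{r+1}$ shares a ball with $c_r$. By the definition of a chain, $c\ne c_r$.

Any exposed collision can be put first. The induction hypothesis therefore gives $K_{0,n}=K_0K_n(\delta_j)$ for each $j\le r$. If the proposition fails, there is an automorphism $\sigma$ of $K_{0,n}$ over $K_0K_n$ that changes the signs of all of $\delta_1,\dots,\delta_r$. On $K_{0,r}$ it is the product of the automorphisms $\sigma_j$ over $K_0$ that change only the sign of $\delta_j$.

Extend the valuation $\operatorname{ord}_{\Delta_c}$ of $K_r$ to a valuation $w$ of $K_{0,r}$. This extension is unramified. The automorphism $\sigma_j$ sends $z_r$ to $z_r^{(-2)}$, with iterates taken for the type $c_j$. By Lemma A.2(c), the restriction of $w\circ\sigma_r$ to $K_r$ is the valuation of a prime of degree at least four. This prime involves only the balls of $c$ and $c_r$.

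Apply $\sigma_{r-1},\dots,\sigma_1$ in turn. At each step, one ball of $c_j$ does not occur in the current prime. By Lemma 1.1, that prime has a single sheet for $c_j$, so its degree does not decrease by Lemma A.2(a). Thus $w\circ\sigma$ restricts to $\operatorname{ord}_P$ on $K_r$, with $\deg P\ge4$.

By Lemma A.3, $\operatorname{ord}_P$ has an unramified extension to $K_{r,n}$. By linear disjointness, $w\circ\sigma$ has an unramified extension to $K_{0,n}$. It assigns the value $1$ to $\sigma(\Delta_c(z_r))=(\sigma\delta_{r+1})^2$, which is a contradiction. ∎

*Proof of Proposition 4.3.* Call a collision *affected* if it involves ball $i$, or shares a ball with an earlier affected collision. Reorder the chain so that the unaffected collisions come first. They leave $\ell$ and $B$ unchanged, and their roots lie in $B$, so we may discard them. Some collision remains, since $g$ is not a square in $B(\ell)$. Now $c_1$ involves ball $i$ and is the only exposed collision.

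Let $B_0$ be generated over $F$ by the other lines of the new initial state, so that $K_0=B_0(\ell)$. We show by induction that $K_{0,j}$ and $B$ are linearly disjoint over $B_0$. If this first fails at $j$, then $\delta_j\in BK_{0,j-1}$. Galois theory gives
$$K_{0,j}=K_{0,j-1}(\sqrt b)\quad\text{for some }b\in B_0 .$$
Thus $b\,\Delta_{c_j}(z_{j-1})$ is a square in $K_{0,j-1}$.

Apply Lemma A.3 to the reversed chain $z_{j-1},\dots,z_0$ and to $\Delta_{c_j}$. It yields a prime $P$ of the initial state with $\operatorname{ord}_Pb$ odd. This prime does not involve $\ell$, so $P\ne\Delta_{c_1}$. By Lemma A.3, $\operatorname{ord}_P$ has an unramified extension to $K_{0,j}$. This contradicts $\sqrt b\in K_{0,j}$, and proves the linear disjointness.

Finally, the valuation $\operatorname{ord}_g$ of $B(\ell)$ is an unramified extension of $\operatorname{ord}_P$ on $K_0$, where $P$ is the irreducible polynomial divisible by $g$. It has positive degree. If $P\ne\Delta_{c_1}$, then Lemma A.3 and linear disjointness give a $\mathbb Z$-valued valuation of $BK_{0,n}$ for which $g$ has value $1$. This is impossible because $g$ is a square. Hence $g$ divides $\Delta_{c_1}$, which is irreducible in $B[a,v]$ by Lemma 1.1. ∎
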